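\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,stmaryrd}
\usepackage[bookmarks=false]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{thm-intro}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Y}{\mathbb{Y}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\gl}[1]{\mathfrak{gl}_{#1}}
\newcommand{\ob}{\mathbf{o}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Cone}{\mathrm{Cone}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\cx}[1]{\llbracket #1\rrbracket}
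\newcommand{\KR}[1]{\overline{\mathrm{KhR}}{}^{\infty}(#1)}
\newcommand{\KRN}[1]{\overline{\mathrm{KhR}}{}^{\gl{N}}(#1)}

\begin{document}

\title{Failure of self-symmetry for colored HOMFLY-PT homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the $a$- and $q$-degrees of colored HOMFLY-PT homology in families of knots that differ by full twists. We then construct hyperbolic ribbon knots whose $\bigwedge^r$-colored homology, in a suitable $a$-degree, is no wider than their uncolored homology, up to a bounded error. For every $r\geq 2$, this disproves the conjecture of Gorsky, Gukov and Sto\v{s}i\'c that colored HOMFLY-PT homology carries a self-symmetric fourth grading extending the uncolored $q$-grading. It also shows that the colored differentials conjectured by Gukov and Sto\v{s}i\'c do not exist with the predicted regrading, even as spectral sequences.

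\smallskip
\noindent Keywords: \textbf{Knot homology, HOMFLY-PT, fourth grading, colored differential, full twist.}
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

The reduced HOMFLY-PT polynomial of a knot does not change when $q$ is inverted. This symmetry is lost for the colored polynomials $P^r(a,q)$ with $r\geq 2$, which interpolate the Reshetikhin--Turaev invariants \cite{RT} of the exterior powers $\bigwedge^r\C^N$ via $a=q^N$. On the other hand, different colors are tied together by identities such as
\begin{equation}\label{eqn-identities}
P^r(q^{r+1},q)=P^1(q^{r+1},q),\qquad P^r(1,q)=P^1(1,q^r).
\end{equation}

All of these invariants have been categorified. Building on the work of Khovanov--Rozansky \cite{KR1,KR2}, colored $\gl{N}$ homologies were constructed by Wu \cite{Wu1} and Yonezawa \cite{Yon}, and colored HOMFLY-PT homologies by Mackaay--Sto\v{s}i\'c--Vaz \cite{MSV} and Webster--Williamson \cite{WW}. Extending results of Rasmussen \cite{Ras}, Wedrich \cite{Wed} defined a finite-dimensional \emph{reduced} colored HOMFLY-PT homology $\KR{\K^r}$ for a knot $\K$ labelled by $\bigwedge^r$, and identified it with the large $N$ limit of the reduced $\gl{N}$ homologies.

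Physics predicts a rigid structure on these spaces. Dunfield--Gukov--Rasmussen \cite{DGR} conjectured that the symmetry $q\leftrightarrow q^{-1}$ lifts to the uncolored homology, and this is now a theorem of Oblomkov--Rozansky \cite{OR} and Gorsky--Hogancamp--Mellit \cite{GHM}. Gukov--Sto\v{s}i\'c \cite{GS} conjectured that the identities \eqref{eqn-identities} lift to \emph{colored differentials}. Gorsky--Gukov--Sto\v{s}i\'c \cite{GGS} conjectured that the lost symmetry reappears in every color once a \emph{fourth grading} is taken into account, and this was extended to links in \cite{GNSSS}. Parts of the picture have been confirmed. Wedrich proved exponential growth in the color and constructed color-reducing spectral sequences without control of the $q$-degree, and for torus knots there are results of Conners \cite{Con} and Xu \cite{Xu}. The existence of the fourth grading is one of the open problems in \cite[Section 1.3]{Wed}.

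The purpose of this paper is to show that the conjectured fourth grading does not exist in general, in any color $r\geq 2$, and that the same is true of one of the colored differentials.

\subsection{Twisting, categorified}
We write $\supp^r(\K)\subset\Z^2$ for the set of $(a,q)$-bidegrees in which $\KR{\K^r}$ is non-zero. In a twist family, the colored polynomials are linear combinations of powers of the eigenvalues of the full twist, so their Newton polygons are easy to bound. Our first result says that the homology obeys the same kind of bound.

\begin{thm-intro}\label{thm-1}
Let $\K_{(m)}$ be the framed knots obtained from a fixed knot by inserting $m\in\Z$ full twists into a fixed collection of strands. Then $\supp^r(\K_{(m)})$ lies within bounded distance of $m\Pi$, for an explicit polygon $\Pi$ that depends only on $r$ and on the orientations of these strands. See Corollary~\ref{cor-polygon}.
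\end{thm-intro}

A refinement of the proof, applied to two nested twist regions, produces knots whose homology does not become wider when the color is increased.

\begin{thm-intro}\label{thm-2}
There is a sequence of ribbon knots $\K_n$ with the following properties for all large $n$.
\begin{enumerate}
\item The knot $\K_n$ is hyperbolic.
\item The set $\supp^1(\K_n)$ contains two points $(i_n,\pm j_n)$ with $i_n=6n+O(1)$ and $j_n=4n+O(1)$.
\item For every $r$ and $B$ there is a constant $C$, independent of $n$, such that all $(i,j)\in\supp^r(\K_n)$ with $|i-6n|\leq B$ satisfy $|j|\leq 4n+C$.
\end{enumerate}
See Theorem~\ref{thm-support}, Lemma~\ref{lem-hyperbolic} and Proposition~\ref{prop-monomials}.
\end{thm-intro}

The knots $\K_n$ are band sums of two unknots. When the band is highly twisted, the $a$-grading sorts the colored homology by the amount of color that passes through the band. In the first non-trivial range of $a$-degrees only one of the $r$ units passes, so that the knotting of the band is seen exactly as in the uncolored theory.

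On the level of polynomials this is the mechanism behind the cyclotomic, or differential, expansion \cite{Hab,KM}. That knotted bands can make the HOMFLY-PT polynomial wide was observed by Morton \cite{Mor}. Filtering twists by through-degree is an idea of Rozansky \cite{Roz}, developed for colored complexes in \cite{Cau,HRW,Wa3}. Our treatment of band sums is modelled on the uncolored results of Wang \cite{Wa1}, and our use of Koszul complexes along skein trees on \cite{Ras,GHM}.

\subsection{The conjectured structure}
We recall the relevant predictions of \cite[Section 3]{GGS}; see also \cite[Section 2]{NO}. The $\bigwedge^r$-colored homology should have gradings $a$, $q$ and two homological gradings $t_{\mathrm{r}}$, $t_{\mathrm{c}}$. The combination $Q=(q+t_{\mathrm{r}}-t_{\mathrm{c}})/r$ should agree with $q$ for $r=1$. The \emph{self-symmetry} is an involution which acts on degrees by
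\[
(a,Q,t_{\mathrm{r}},t_{\mathrm{c}})\mapsto(a,-Q,t_{\mathrm{r}}-rQ,t_{\mathrm{c}}-Q),\quad\text{and hence by}\quad q\mapsto q-(r+1)Q.
\]
Moreover, there should be two colored differentials, each of which has the uncolored homology as its homology. These identifications preserve $a$ and $Q$. In accordance with \eqref{eqn-identities}, the first preserves $q$ and the second multiplies it by $r$. All of this is understood up to overall shifts proportional to a Rasmussen-type invariant $S(\K)$, which is zero for slice knots. We omit these shifts here and allow for them in Section~\ref{sec-obstruction}.

\begin{thm-intro}\label{thm-3}
Let $r\geq 2$. For all sufficiently large $n$, the homology $\KR{\K_n^r}$ admits no additional grading $Q$ with the following two properties.
\begin{itemize}
\item[(S)] The set of $(a,q,Q)$-degrees in which it is non-zero is invariant under $(i,j,k)\mapsto(i,j-(r+1)k,-k)$.
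\item[(C)] It is non-zero in $(a,Q)$-degree $(i,j)$ for every $(i,j)\in\supp^1(\K_n)$.
\end{itemize}
See Theorem~\ref{thm-nogo}.
\end{thm-intro}

Condition (C) is a very weak way of saying that $Q$ extends the uncolored $q$-grading. It follows from the existence of either colored differential. It also holds if the exponential growth spectral sequence $\KR{\K_n^r}\rightsquigarrow\KR{\K_n^1}^{\otimes r}$ of \cite[Theorem 4]{Wed} respects $a$ and $Q$. The next theorem does not involve a fourth grading at all.

\begin{thm-intro}\label{thm-4}
Let $r\geq 2$. For all sufficiently large $n$, no $(a,q)$-graded subquotient of $\KR{\K_n^r}$ is isomorphic to $\KR{\K_n^1}$ with its $q$-degrees multiplied by $r$. See Theorem~\ref{thm-nogo}.
\end{thm-intro}

Thus the second colored differential cannot be rescued by replacing it with a spectral sequence, nor $Q$ by replacing it with a filtration. Changing the definition of colored HOMFLY-PT homology does not help either. We only use that it is finite-dimensional and computes colored $\gl{N}$ homology for large $N$, and these properties are part of the conjectures.

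\subsection{Open problems}
The following questions are left open by our results.
\medskip

\noindent\textit{Small examples.} We have not estimated the constants in Theorem~\ref{thm-2}, and our lower bound for $n$ depends on $r$. What is the simplest counterexample? Is there one knot for which the conjectures fail in all colors $r\geq 2$?
\medskip

\noindent\textit{Two-bridge knots and torus knots.} Most of the evidence in \cite{GGS} comes from these two families, and our theorems say nothing about them. It would be interesting to characterize the knots that do have a self-symmetry.
\medskip

\noindent\textit{Another fourth grading.} Theorem~\ref{thm-3} leaves room for a natural self-symmetric grading that violates (C). In view of the second identity in \eqref{eqn-identities}, one might look for a grading that behaves like the Alexander grading and is bounded in terms of the Seifert genus.
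\medskip

\noindent\textbf{Outline of the paper:} In Section~\ref{sec-glN} we introduce marked diagrams, whose $\gl{N}$ homology can be bounded uniformly in $N$, and we decompose their full twists. In Section~\ref{sec-HOMFLY} we pass to HOMFLY-PT homology and prove Theorems~\ref{thm-1}--\ref{thm-4}. The basic finiteness result for marked diagrams is proved in the appendix, Section~\ref{sec-app}, using only Sections~\ref{sec-foams} and~\ref{sec-markings}.
\medskip

\noindent\textbf{Conventions:} We work over $\C$. Diagrams are oriented and blackboard framed, and knots are $0$-framed unless a framing is specified. We identify the monomial $a^iq^j$ with the point $(i,j)\in\Z^2\subset\R^2$. It acts on $\gl{N}$ complexes by shifting the $q$-degree by $iN+j$. Homological degrees play no role, and all equivalences are understood up to homological shift. The opposite sign convention for crossings would replace all knots by their mirror images.

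\section{Marked colored $\gl{N}$ homology}\label{sec-glN}

Section~\ref{sec-foams} lists the known properties of $\gl{N}$ foams that we use. Section~\ref{sec-markings} introduces markings, and Section~\ref{sec-twists} deals with full twists.

\subsection{Foams}\label{sec-foams}
A \emph{diagram} is a diagram of a knotted web in a disk, that is, of an oriented trivalent graph with positive integer labels that add up at the merge and split vertices. By an \emph{edge} we mean an edge of the underlying graph, so edges continue through crossings. Circles without vertices count as edges.

For each $N$, a diagram $D$ determines a bounded complex $\cx{D}$ over the graded category of $\gl{N}$ foams, which we regard as an object of the homotopy category. For closed $D$ it is a complex of graded vector spaces. We refer to \cite{Wu1,QR,RWa,ETW} for the construction and for the facts below, and to \cite[Section 2]{Wa2} for a summary. Let $\X$ be an alphabet of $k$ variables of degree $2$, and let
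\[
H_k=\Sym(\X)/\langle h_{N-k+1}(\X),\dots,h_N(\X)\rangle
\]
be the cohomology ring of the Grassmannian.

\begin{itemize}
\item[(F1)] \emph{Gluing.} The complex of a diagram that is glued from pieces is the tensor product of the complexes of the pieces. This operation is exact in each argument.

\item[(F2)] \emph{Crossings.} Consider an upward crossing $c_\pm$ of sign $\pm$ with labels $k\geq l$. Its complex has the terms $q^{\pm(l-j)}W_j$ for $0\leq j\leq l$, in consecutive homological degrees. Here $W_j$ is the ladder web with two oppositely oriented rungs of labels $j$ and $k-l+j$. Between the rungs, its uprights have labels $k+j$ and $l-j$. Edges of label $0$ are erased.

\item[(F3)] \emph{Isotopy} \cite[Theorem 3.5]{ETW}. The complex is invariant under \emph{regular isotopy}, by which we mean planar isotopy, Reidemeister 2 and 3 moves, and sliding vertices over or under strands. A curl of sign $\pm$ on a $k$-labelled edge contributes the shift $(a^kq^{-k(k-1)})^{\pm1}$.

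\item[(F4)] \emph{Decorations.} At every point of a $k$-labelled edge, $\Sym(\X)$ acts by chain maps, and these actions commute. At a vertex, the alphabet of the thick edge is the union of the other two. On the complex of a crossing, the actions at the two ends of a strand are homotopic \cite[Proposition 5.7]{RW}.

\item[(F5)] \emph{Web relations.} An edge of label $k+l$ is a direct summand of $q^{kl}$ times the digon with labels $k$ and $l$. The two ways of merging three edges are isomorphic, and so are the two ways of splitting an edge into three.

\item[(F6)] \emph{Arcs and circles.} A $k$-labelled arc has endomorphism algebra $H_k$, and a circle evaluates to $q^{-k(N-k)}H_k$. Every web with two boundary points is a direct sum of shifted arcs \cite[Section 2.3]{Wed}. Up to a shift, $\Hom(W,W')$ is the evaluation of $W'$ glued to the reflection of $W$, naturally in $W'$.

\item[(F7)] \emph{Equivariance} \cite{Wu2,ETW}. By (F6), a diagram with two $k$-labelled endpoints defines a complex of free $H_k$-modules. It is obtained by base change from a bounded complex of free modules over the equivariant cohomology ring $\Sym(\X|\Y)$, where $|\Y|=N-k$. The base change sends $e_i(\Y)$ to $(-1)^ih_i(\X)$.
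\end{itemize}

The following notation records statements that are uniform in $N$.

\begin{defi}
Let $D,D_1,\dots,D_p$ be diagrams with the same boundary, and let $s_1,\dots,s_p$ be monomials in $a$ and $q$. We write
\[
D\in\langle s_1D_1,\dots,s_pD_p\rangle
\]
if, for all large $N$, the complex $\cx{D}$ can be obtained from the $s_i\cx{D_i}$ by homological shifts, cones of degree zero maps and passage to direct summands. Further $q$-shifts are not allowed.

A closed diagram is \emph{supported on} $R\subset\R^2$ if there is a finite set $R_0\subset R\cap\Z^2$ such that, for all large $N$, its homology is concentrated in the $q$-degrees $iN+j$ with $(i,j)\in R_0$.
\end{defi}

This relation is transitive, and by (F1) it persists when all diagrams are glued into the same surrounding diagram. If the $D_i$ are closed and supported on $R_i$, then $D$ is supported on $\bigcup_i(s_i+R_i)$.

\subsection{Markings}\label{sec-markings}
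A circle is not supported on any set, since its homology grows with $N$. Markings remove this growth.

\begin{defi}
A \emph{marking} is a point on an edge, away from the crossings. If the edge has label $k$, it stands for the Koszul complex
\[
\bigotimes_{i=1}^k\Cone\big(e_i(\X)\colon q^{2i}\,\mathrm{id}\to \mathrm{id}\big)
\]
on a short segment of that edge. From now on diagrams may carry markings. A diagram is \emph{anchored} if every edge ending on the boundary carries a marking and every oriented cycle in the underlying graph passes through a marking.
\end{defi}

If an anchored diagram is glued into a larger one, then every oriented cycle that meets it passes through a marking. We will use this to check that diagrams are anchored.

\begin{lem}\label{lem-markings}
Let $D'$ be obtained from a diagram $D$ by adding markings.
\begin{enumerate}
\item Markings can be moved through crossings without changing the complex. In particular, (F3) holds for marked diagrams.
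\item We have $D'\in\langle sD\mid s\in\Sigma\rangle$ for a finite set $\Sigma$ of powers of $q$.
\item If $D$ is anchored, then also $D\in\langle sD'\mid s\in\Sigma\rangle$ for such a set $\Sigma$.
\end{enumerate}
The sets $\Sigma$ depend only on the underlying labelled graph and its markings, and not on the crossings.
\end{lem}

\begin{proof}
Regard a marking as $k$ two-term complexes placed at consecutive points of the edge. Cones of homotopic maps are isomorphic, so by (F4) and (F1) these can be moved through a crossing one at a time. This proves (1), and (2) is clear from the definition.

For (3), let $A$ be the tensor product of the rings $\Sym(\X_e)$ over all edges $e$, modulo the vertex relations of (F4) and the elements of positive degree on edges that are marked in $D$. Those elements are null-homotopic on a marking. By (F4), the ring $A$ therefore acts on $\cx{D}$ in the homotopy category. It acts in the same way on any complex obtained from $\cx{D}$ by inserting further two-term complexes as above.

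We claim that $A$ is finite-dimensional. A complex point of its spectrum assigns a multiset of complex numbers to each edge, additively at vertices, such that only zeros occur on marked edges. Suppose that some $z\neq 0$ occurs on an edge. This edge is unmarked, so it does not end on the boundary, and $z$ occurs on an edge following it. Continuing in this way, we find an unmarked oriented cycle, which is impossible. So the spectrum is a single point, and the claim follows.

Hence there is an exponent $p$, depending only on $A$, such that $f^p$ is null-homotopic for each generator $f=e_i(\X_e)$. A complex is then a direct summand of $\Cone(f^p)$. By the octahedral axiom, $\Cone(f^p)$ is an iterated cone of the complexes $q^{2it}\Cone(f)$ for $0\leq t<p$. Now insert the two-term complexes of the new markings one at a time.
\end{proof}

In Proposition~\ref{prop-finite} we show that \emph{every closed anchored diagram is supported on a finite set}.

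\subsection{Full twists}\label{sec-twists}
An \emph{object} is a finite sequence of labelled points, each oriented upwards or downwards. A diagram in a rectangle is read as a map from the object at the bottom to the object at the top, and $AB$ denotes $A$ stacked on $B$. For $Z\colon\ob\to\ob$ we write $Z^\bullet$ for $Z$ with an additional marking next to every boundary point.

Let $\theta_\ob^{\pm1}$ be the blackboard cable by $\ob$ of a curl of sign $\pm$. It is regularly isotopic to a full twist braid with a curl on each strand. Sliding along the cable shows that
\begin{equation}\label{eqn-central}
\theta_\ob^m A\simeq A\,\theta_{\ob'}^m\quad\text{for every diagram }A\colon\ob'\to\ob.
\end{equation}

\begin{defi}
Consider the following moves on the labels $k\geq l$ of two points of an object, where $1\leq d\leq l$:
\begin{align*}
(k,l)&\mapsto(k+d,l-d)&&\text{if the points have the same orientation,}\\
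(k,l)&\mapsto(k-d,l-d)&&\text{if they have opposite orientations.}
\end{align*}
Points of label $0$ are deleted. We write $\ob'\preceq\ob$ if $\ob'$ is obtained from $\ob$ by such moves and reordering, and $\ob'\prec\ob$ if at least one move is used. If $\ob$ has labels $k_1,k_2,\dots$, we put
\[
\lambda(\ob)=\prod_i a^{k_i}q^{-k_i(k_i-1)}\prod_{i<j}q^{2\min(k_i,k_j)},
\]
where the second product runs over pairs of points with the same orientation. Let $\Pi(\ob',\ob)\subset\R^2$ be the convex hull of the $\lambda(\ob'')$ with $\ob'\preceq\ob''\preceq\ob$, and let $\Pi(\ob)$ be the convex hull of all $\lambda(\ob'')$ with $\ob''\preceq\ob$.
\end{defi}

The second move lowers the sum of the labels. The first preserves it and raises the sum of their squares. We can therefore argue by induction along $\prec$.

\begin{exa}\label{exa-polygons}
Let $\bb_k$ consist of two oppositely oriented points of label $k$. Up to order, the objects $\preceq\bb_r$ are the $\bb_k$ with $0\leq k\leq r$, where $\bb_0$ is empty, and
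\[
\lambda(\bb_k)=a^{2k}q^{-2k(k-1)}.
\]
On the objects $\preceq\bb_1\bb_1$, the function $\lambda$ takes the values $a^4q^4$, $a^4$, $a^4q^{-4}$, $a^2$ and $1$. So $\Pi(\bb_1\bb_1)$ is the triangle with vertices $(0,0)$ and $(4,\pm4)$. For every $l$, the polygon $\Pi(\bb_l\bb_l)$ lies in $a$-degrees at most $4l$.
\end{exa}

\begin{lem}\label{lem-onetwist}
Let $\epsilon=\pm1$. There are finitely many monomials $s_\beta$ and unmarked diagrams $A_\beta B_\beta\colon\ob\to\ob_\beta\to\ob$ without oriented cycles, such that $\ob_\beta\prec\ob$ and
\[
\theta_\ob^\epsilon\in\langle\lambda(\ob)^\epsilon\,\mathrm{id}_\ob,\ s_\beta A_\beta B_\beta\rangle.
\]
\end{lem}

\begin{proof}
We treat $\epsilon=1$; the other case is the mirror image. Removing the curls by (F3) contributes the first product in $\lambda(\ob)$ and leaves the full twist braid. This braid becomes trivial when all crossings in one of its two half twists are changed, and each pair of strands contributes exactly one of these crossings. We change them one at a time. Let $k\geq l$ be the labels at the crossing in question.

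If the two strands have the same orientation, the crossing is positive. By (F2), the complexes of $c_+$ and $c_-$ have $q^lW_0$ and $q^{-l}W_0$ as end terms. Hence $c_+$ is built from $q^{2l}c_-$ and fixed shifts of the $W_j$ with $j\geq 1$. Cut between its rungs, $W_j$ factors through labels $(k+j,l-j)$, which is a move of the first kind.

If the strands have opposite orientations, we use the other end term $W_l$, which is unshifted in both complexes. Hence each of $c_\pm$ is built from the other, without a shift, and fixed shifts of the $W_j$ with $j<l$. The ladder now lies sideways in the braid. Cut through its rungs, $W_j$ factors through oppositely oriented points with labels $(k-l+j,j)$, which is a move of the second kind.

The shifts accumulate to $\lambda(\ob)$. Every other term is a braid in which one crossing has been replaced by a ladder. It has no oriented cycle, because the ladder has none and every strand leaving the ladder runs to the boundary.
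\end{proof}

\begin{prop}\label{prop-twists}
Fix an object $\ob$ and $\epsilon=\pm1$. There are a constant $C$ and finitely many anchored diagrams $Z_\alpha\colon\ob\to\ob_\alpha\to\ob$ with $\ob_\alpha\preceq\ob$ such that, for all $m\geq 0$,
\[
(\theta_\ob^{\epsilon m})^\bullet\in\big\langle sZ_\alpha\ \big|\ s\text{ has distance at most $C$ from }\epsilon m\,\Pi(\ob_\alpha,\ob)\big\rangle.
\]
\end{prop}

\begin{proof}
Again let $\epsilon=1$, and write $\lambda=\lambda(\ob)$. We use induction along $\prec$. Apply Lemma~\ref{lem-onetwist} to one of the $m$ twists and use \eqref{eqn-central}. This gives
\[
(\theta_\ob^m)^\bullet\in\big\langle\lambda(\theta_\ob^{m-1})^\bullet,\ s_\beta(A_\beta\,\theta_{\ob_\beta}^{m-1}B_\beta)^\bullet\big\rangle.
\]
The first generator carries the same markings as the left-hand side, and its shift is exactly $\lambda$. We can therefore iterate and obtain
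\[
(\theta_\ob^m)^\bullet\in\big\langle\lambda^m\,\mathrm{id}_\ob^\bullet,\ \lambda^js_\beta(A_\beta\,\theta_{\ob_\beta}^{m-1-j}B_\beta)^\bullet\ \big|\ 0\leq j<m\big\rangle.
\]
The first generator has the required form. The others are anchored, and their underlying graphs do not depend on $m$ or $j$. By Lemma~\ref{lem-markings}(3) we may replace the inner twist by $(\theta_{\ob_\beta}^{m-1-j})^\bullet$, at the cost of shifts from a fixed finite set.

Now the induction hypothesis for $\ob_\beta$ applies. It yields finitely many diagrams $(A_\beta Z_\gamma B_\beta)^\bullet$, which are anchored and factor through objects $\ob_\gamma\preceq\ob_\beta$. Their shifts lie within bounded distance of
\[
j\lambda+(m-1-j)\,\Pi(\ob_\gamma,\ob_\beta)\subset(m-1)\,\Pi(\ob_\gamma,\ob),
\]
and hence within bounded distance of $m\,\Pi(\ob_\gamma,\ob)$.
\end{proof}

\begin{cor}\label{cor-closed}
Let $D_m$, for $m\in\Z$, be closed anchored diagrams that agree outside a rectangle and are equal to $\theta_\ob^m$ inside it. Then $D_m$ is supported within distance $C$ of $m\Pi(\ob)$, for a constant $C$ independent of $m$.
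\end{cor}

\begin{proof}
By Lemma~\ref{lem-markings}(3) we may replace $\theta_\ob^m$ by $(\theta_\ob^m)^\bullet$. Apply Proposition~\ref{prop-twists}. Inserting the $Z_\alpha$ into the rectangle gives finitely many closed anchored diagrams, each of which is supported on a finite set by Proposition~\ref{prop-finite}.
\end{proof}

\section{Colored HOMFLY-PT homology}\label{sec-HOMFLY}

In Section~\ref{sec-construction} we compare marked $\gl{N}$ homology with HOMFLY-PT homology and prove Theorem~\ref{thm-1}. Sections~\ref{sec-bands} and~\ref{sec-choice} contain the proof of Theorem~\ref{thm-2}, and Section~\ref{sec-obstruction} the proofs of Theorems~\ref{thm-3} and~\ref{thm-4}.

\subsection{Construction}\label{sec-construction}
Let $\K$ be a framed knot. Cutting $\K^r$ open gives a complex $C(\K^r)$ of free $H_r$-modules, and the reduced colored $\gl{N}$ homology $\KRN{\K^r}$ is the homology of $C(\K^r)\otimes_{H_r}\C$. For the $0$-framed unknot it is $\C$ in degree zero. The following is all that we need to know about $\KR{\K^r}$. It also fixes our normalization of the $a$- and $q$-gradings.

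\begin{thm}[{Wedrich \cite[Theorem 2 and Section 3.3]{Wed}}]\label{thm-largeN}
The space $\KR{\K^r}$ is finite-dimensional. For all large $N$, the part of $\KRN{\K^r}$ in $q$-degree $d$ is isomorphic to the direct sum of the parts of $\KR{\K^r}$ in the bidegrees $(i,j)$ with $iN+j=d$.
\end{thm}

In particular, every monomial of the reduced colored HOMFLY-PT polynomial lies in $\supp^r(\K)$.

\begin{lem}\label{lem-compare}
Suppose that an $r$-labelled diagram of $\K$ with at least one marking is supported on $R$. Then $\supp^r(\K)\subset R+(r,-r^2)$.
\end{lem}

\begin{proof}
All markings after the first are cones of null-homotopic maps. So the complex with a single marking is a direct summand, and we may assume that there is only one.

Put $A=\Sym(\X)$ with $|\X|=r$. The base change in (F7) factors through $A$. Hence $C(\K^r)\simeq\widetilde C\otimes_AH_r$ for a bounded complex $\widetilde C$ of free $A$-modules. The marking is a free resolution of the $A$-module $\C$, so the complex of the marked diagram is
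\[
a^{-r}q^{r^2}\,\widetilde C\otimes_A\big(H_r\otimes^{\mathbf L}_A\C\big).
\]
We can also compute the derived tensor product from the Koszul resolution of $H_r$, since $h_{N-r+1},\dots,h_N$ is a regular sequence. The result is a direct sum of shifted copies of the $A$-module $\C$ with zero differential, and one copy is unshifted. As $\widetilde C\otimes_A\C\simeq C(\K^r)\otimes_{H_r}\C$, the marked homology contains $a^{-r}q^{r^2}\,\KRN{\K^r}$.

Finally, $(i,j)\mapsto iN+j$ is injective on any given finite set for large $N$, so the claim follows from Theorem~\ref{thm-largeN}.
\end{proof}

\begin{cor}\label{cor-polygon}
Let $\K_{(m)}$ be framed knots whose $r$-labelled diagrams agree outside a rectangle and are equal to $\theta_\ob^m$ inside it. Then $\supp^r(\K_{(m)})$ lies within bounded distance of $m\Pi(\ob)$.
\end{cor}

\begin{proof}
A knot diagram with one marking is anchored. Combine Corollary~\ref{cor-closed} with Lemma~\ref{lem-compare}.
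\end{proof}

\subsection{Band sums}\label{sec-bands}
Fix two disjoint, unnested circles $U_1$, $U_2$ in the plane, and a small rectangle outside both, which we call the \emph{box}.

\begin{defi}
A \emph{core} is a diagram of an arc $\gamma$ from $U_1$ to $U_2$, which may cross itself and the circles, and which meets the box in two parallel segments. For $n\geq 0$, let $\gamma_n$ be obtained from $\gamma$ by inserting $n$ negative twists $\theta^{-n}$ into these two segments.

The blackboard double of $\gamma_n$ is a band from $U_1$ to $U_2$, and we orient the circles so that the band sum is an oriented knot. Labelled by $r$, the band has cross-section $\bb_r$. For $Z\colon\bb_r\to\bb_r$, we write $K_n[Z]$ for the $r$-labelled band sum with $Z$ inserted at the beginning of the band. We define $\K_n$ to be the knot with diagram $K_n[\theta^{5n}]$.
\end{defi}

The knots $\K_n$ are ribbon. Their diagrams have writhe zero, because the crossings of a band come in cancelling pairs. We also write $O[Z]$ for $Z$ closed off by a cup below and a cap above. This is the result of inserting $Z$ into the trivial band between two circles.

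The next lemma lets us discard all terms of Proposition~\ref{prop-twists} in which no color passes through the band.

\begin{lem}\label{lem-cancel}
For each $n$ and $N$ there is an exact functor $E$, commuting with $q$-shifts, from the homotopy category of complexes of webs $\bb_r\to\bb_r$ to that of complexes of graded vector spaces, with the following properties.
\begin{enumerate}
\item $E(Z)$ is the cone of a map $\cx{O[Z]}\to\cx{K_n[Z]}$ of $q$-degree zero.
\item $E(Z)$ is acyclic if $Z$ factors through the empty object.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W\colon\bb_r\to\bb_0\to\bb_r$ consist of a cap and a cup, and put $d=r(N-r)$. By (F6) we have $\End(W)=H_r\otimes H_r$ and $\cx{O[Z]}\cong q^{-2d}\Hom(W,Z)$, naturally in $Z$.

Retracting the two halves of the severed band is a regular isotopy from $K_n[W]$ to $U_1\sqcup U_2$. By (F3) and (F4), the homology of $K_n[W]$ is therefore a free $\End(W)$-module of rank one, generated in $q$-degree $-2d$. Choose a cycle $v$ that represents a generator. Then $f\mapsto K_n[f](v)$ defines a chain map
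\[
q^{-2d}\Hom(W,Z)\to\cx{K_n[Z]}
\]
of $q$-degree zero, which is strictly natural in $Z$. Let $E(Z)$ be its cone.

By the choice of $v$, the complex $E(W)$ is acyclic. If $Z$ factors through the empty object, then (F6) shows that the terms of $\cx{Z}$ are direct sums of shifts of $W$. So $E(Z)$ is acyclic as well.
\end{proof}

\begin{thm}\label{thm-support}
Fix a core and $r\geq 1$. There is a constant $C$ such that, for all $n\geq0$, every $(i,j)\in\supp^r(\K_n)$ satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] $|i|\leq C$ and $|j|\leq C$;
\item[(b)] $i\geq 6n-C$ and $|j|\leq 4n+r(i-6n)+C$;
\item[(c)] $r\geq 2$ and $i\geq 12n-C$.
\end{enumerate}
\end{thm}

\begin{proof}
In this proof, $O(1)$ denotes quantities bounded independently of $n$. Put $T=(\theta_{\bb_r}^{5n})^\bullet$. By Lemma~\ref{lem-compare}, it suffices to show that $K_n[T]$ is supported on a region of the stated form.

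Proposition~\ref{prop-twists} builds $T$ from diagrams $sZ_\alpha$, where the $Z_\alpha$ come from a finite list independent of $n$. Each $Z_\alpha$ factors through $\bb_l$, up to order, for some $l=l_\alpha\leq r$. Apply the functor $E$. The terms with $l=0$ become acyclic by Lemma~\ref{lem-cancel}(2). Using Lemma~\ref{lem-cancel}(1), first for $T$ and then for the remaining $Z_\alpha$, we get
\begin{equation}\label{eqn-decomposition}
K_n[T]\in\big\langle O[T],\ sO[Z_\alpha],\ sK_n[Z_\alpha]\ \big|\ l_\alpha\geq 1\big\rangle.
\end{equation}
Here $s$ lies within bounded distance of $5n\,\Pi(\bb_l,\bb_r)$. For $1\leq k\leq r$ we have $\lambda(\bb_k)=(2+u,-ku)$ with $u=2(k-1)$. It follows that
\begin{equation}\label{eqn-shift}
s=(10n+u,-v)+O(1)\quad\text{with}\quad u\geq 10(l-1)n\quad\text{and}\quad 0\leq v\leq ru.
\end{equation}

We consider the three kinds of generators in \eqref{eqn-decomposition} in turn. The diagram $O[T]$ is regularly isotopic to a circle with four markings. By Proposition~\ref{prop-finite} it is supported on a fixed finite set, which gives (a).

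The $O[Z_\alpha]$ are finitely many closed anchored diagrams, so they are also supported on a fixed finite set. By \eqref{eqn-shift}, the $sO[Z_\alpha]$ satisfy (b).

It remains to treat $K_n[Z_\alpha]$, which is anchored. Cut $Z_\alpha$ into two halves at the level where it factors through $\bb_l$. Slide the upper half along the band to its far end, using Lemma~\ref{lem-markings}(1). The band is then replaced by the $\bb_l$-cable of $\gamma_n$. Outside the box, the resulting diagram does not depend on $n$. Inside the box it is $\theta^{-n}$ on four strands of label $l$, two in each direction. By Corollary~\ref{cor-closed}, $K_n[Z_\alpha]$ is supported within bounded distance of $-n\Pi(\bb_l\bb_l)$.

We now use Example~\ref{exa-polygons}. For $l=1$, the points $(i',j')$ of $-n\Pi(\bb_1\bb_1)$ satisfy $i'\geq-4n$ and $|j'|\leq 4n$. After the shift \eqref{eqn-shift} we have
\[
i\geq 6n+u-O(1)\quad\text{and}\quad|j|\leq 4n+ru+O(1),
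\]
which implies (b). For $l\geq 2$ we have $i\geq 10ln-4ln-O(1)\geq 12n-O(1)$, which is (c).
\end{proof}

\subsection{Choosing the band}\label{sec-choice}
We now choose the core so that the uncolored homology reaches the bound $4n$ and the knots are hyperbolic. For the first property it is enough to study the reduced HOMFLY-PT polynomials $P_n=P^1(\K_n)$.

Let $N\geq 4$ and $a=q^N$, and let $V$ be the vector representation of quantum $\gl{N}$. The band is colored by $V\otimes V^*=\C\oplus\mathfrak{g}$, where $\mathfrak{g}$ is the irreducible adjoint representation. The twist $\theta$ acts on these two summands by $1$ and $a^2$. The summands of $\mathfrak{g}\otimes\mathfrak{g}$ and their twist eigenvalues are as follows, where we list the non-zero entries of the highest weights.
\[
\begin{array}{c|c|c|c|c}
(2,-2)&(2,-1,-1),\ (1,1,-2)&(1,1,-1,-1)&\mathfrak{g}\text{ (twice)}&\C\\ \hline
a^4q^4&a^4&a^4q^{-4}&a^2&1
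\end{array}
\]
Let $\pi$ be the projector onto the first summand. Color $U_1$ and $U_2$ by $V$, color $\gamma$ by $\mathfrak{g}$, and place $\pi$ in the box. At the ends of $\gamma$ use the inclusion and the projection of $\mathfrak{g}\subset V\otimes V^*$. Let $e(\gamma)$ be the Reshetikhin--Turaev invariant of this graph, divided by the quantum dimension $[N]$ of $V$.

The trivial summand of the band turns $\K_n$ into an unlink and contributes $1$ to $P_n$. Decomposing the remaining contribution in the box gives
\begin{equation}\label{eqn-expansion}
P_n(q^N,q)=1+e(\gamma)\,(a^6q^{-4})^n+\sum_{\mu\in\{a^6,\,a^6q^4,\,a^8,\,a^{10}\}}e_\mu\,\mu^n,
\end{equation}
with coefficients $e_\mu$ that do not depend on $n$.

We call two cores \emph{homotopic} if they are related by isotopies and by crossing changes of the arc with itself, keeping the circles and the contents of the box fixed.

\begin{lem}\label{lem-nonzero}
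There is a homotopy class of cores on which $e(\gamma)\neq 0$ for all $N\geq 4$.
\end{lem}

\begin{proof}
Put $q=\exp(h)$. All morphisms above are defined over $\C[[h]]$. We will find a class on which $e(\gamma)$ vanishes to order exactly two in $h$.

The stevedore knot $6_1$ is a band sum of $U_1$ and $U_2$, and its polynomial expands as $1+8(N^2-1)h^2+O(h^3)$. Add a curl to the core of its band. Draw the curl as the partial closure of a crossing between two parallel strands, and place the box on these strands just above the crossing. Call this core $\gamma^0$. The curl with the projector $\pi$ acts on $\mathfrak{g}$ by a power of $q$ times the ratio of the quantum dimensions of $\operatorname{im}\pi$ and $\mathfrak{g}$. This is a unit in $\C[[h]]$. Hence $e(\gamma^0)$ is a unit times $P^1(6_1)-1$, and it has order exactly two.

An isotopy changes $e(\gamma)$ at most by a framing factor, which is a power of $a^2$ and thus a unit. So it suffices to show that a crossing change $\sigma$ of the arc with itself preserves $e(\gamma)$ modulo $h^3$.

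For $i=1,2$, let $\sigma_i$ change those crossings at which $U_i$ passes under $\gamma$. After applying $\sigma_i$, the circle $U_i$ can be shrunk to a small loop at the end of a $\mathfrak{g}$-colored edge. The invariant then vanishes, because $\Hom(\C,\mathfrak{g})=0$. Extending $e$ linearly, we obtain
\[
e(\gamma)-e(\sigma\gamma)=e\big((1-\sigma)(1-\sigma_1)(1-\sigma_2)\gamma\big).
\]
The three operations act on disjoint sets of crossings, and the two crossings of any pair of representations agree modulo $h$. So the right-hand side is divisible by $h^3$.
\end{proof}

For hyperbolicity we use two results of Myers \cite{My}. A compact, connected, orientable $3$-manifold other than a ball is \emph{excellent} if it is irreducible and boundary-irreducible, contains a two-sided proper incompressible surface, and all its proper incompressible surfaces of Euler characteristic zero are boundary-parallel.
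\begin{itemize}
\item[(M1)] \cite[Theorem 1.1]{My} Consider a non-empty compact proper $1$-manifold in a compact, connected, orientable $3$-manifold. If it meets each boundary sphere in at least two points, then it is homotopic relative to its boundary to a $1$-manifold with excellent exterior.
\item[(M2)] \cite[Lemma 2.1]{My} Suppose that cutting $X$ along a connected, two-sided proper surface $F$ of negative Euler characteristic gives an excellent manifold $X'$. If the two copies of $F$ and their complement in $\partial X'$ are incompressible in $X'$, then $X$ is excellent.
\end{itemize}
Since $\partial X'$ is incompressible, the last hypothesis of (M2) holds whenever the boundary curves of the two copies of $F$ are essential in $\partial X'$.

\begin{lem}\label{lem-hyperbolic}
Every homotopy class contains a core for which $\K_n$ is hyperbolic for all large $n$.
\end{lem}

\begin{proof}
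Thicken the box to a $3$-ball. In the exterior of $U_1$, $U_2$ and this ball, a core consists of three proper arcs, which meet the boundary sphere in four points. By (M1), we can choose $\gamma$ in the given homotopy class so that the exterior $X_0$ of these arcs is excellent.

Let $D_2$ be a disk in the ball that is transverse to the two segments of $\gamma$, and let $c_2=\partial D_2$. Let $X_1$ be the exterior of $U_1\cup U_2\cup\gamma\cup c_2$. Cutting $X_1$ along the pair of pants $D_2\cap X_1$ gives $X_0$. The boundary curves of the pants are parallel to $c_2$ or are meridians of the three arcs. Each of them is either non-separating on the genus three surface $\partial X_0$, or separates it into two parts of positive genus. So $X_1$ is excellent by (M2).

Let $D_1$ be a small disk that meets the band of $\K_0$ in a transverse arc, and let $c_1=\partial D_1$. Let $X_2$ be the exterior of the link $\K_0\cup c_1\cup c_2$. The union of the circles and the band collapses both to $U_1\cup U_2\cup\gamma$ and to the union of $\K_0$ with this transverse arc. Hence cutting $X_2$ along the pair of pants $D_1\cap X_2$ gives $X_1$. On the genus two boundary component of $X_1$, the boundary curves of the pants are non-separating meridians of $\K_0$, and copies of $c_1$, which cut off a torus on either side. So $X_2$ is excellent by (M2).

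By Thurston's hyperbolization theorem \cite{Th}, the link $\K_0\cup c_1\cup c_2$ is hyperbolic. The exterior of $\K_n$ is obtained by filling the cusps of $c_1$ and $c_2$ along slopes $\pm1/(5n)$ and $\pm1/n$. For large $n$ it is hyperbolic by the hyperbolic Dehn surgery theorem \cite{Th}.
\end{proof}

From now on we fix a core that satisfies the conclusions of both Lemma~\ref{lem-nonzero} and Lemma~\ref{lem-hyperbolic}.

\begin{prop}\label{prop-monomials}
For all large $n$, the set $\supp^1(\K_n)$ contains $(0,0)$ and two points $(i_n,\pm j_n)$ with $i_n=6n+O(1)$ and $j_n=4n+O(1)$.
\end{prop}

\begin{proof}
Let $M=\{1,a^6q^{-4},a^6,a^6q^4,a^8,a^{10}\}$. By \eqref{eqn-expansion}, the sequence $P_n$ satisfies the linear recurrence with characteristic roots $M$ after every specialization $a=q^N$ with $N\geq4$. It therefore satisfies this recurrence over $\Z[a^{\pm1},q^{\pm1}]$. Let $\Delta$ be the Vandermonde determinant of $M$. Then there are Laurent polynomials $g_\mu$ with
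\[
\Delta P_n=\sum_{\mu\in M}g_\mu\,\mu^n\quad\text{for all }n\geq 0.
\]
For large $N$ the elements of $M$ remain distinct at $a=q^N$. Comparing with \eqref{eqn-expansion} shows that $g_1=\Delta$ and $g_{a^6q^{-4}}\neq 0$.

The first fact implies that $P_n-1$ lies in $a$-degrees at least $6n-O(1)$, so $P_n$ has constant term $1$ for large $n$. For large $n$ the six summands have no monomials in common. So the second fact implies that $\Delta P_n$, and hence $P_n$, has a monomial $a^{i_n}q^{-j_n}$ within bounded distance of $(6n,-4n)$. Since $P_n$ is a polynomial in $a^{\pm1}$ and $q-q^{-1}$, it also contains $a^{i_n}q^{j_n}$.
\end{proof}

This completes the proof of Theorem~\ref{thm-2}. Indeed, for $|i-6n|\leq B$ and large $n$, only condition (b) of Theorem~\ref{thm-support} can hold.

\begin{rem}
If one does not insist on hyperbolic examples, the explicit core $\gamma^0$ will do. Then $\K_n$ is the stevedore knot with a two-strand torus knot and a number of full twists tied into its band.
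\end{rem}

\subsection{The obstruction}\label{sec-obstruction}
In \cite{GS,GGS}, the invariant $S(\K)$ is read off from the generator of the uncolored homology that survives a cancelling differential, and this generator lies on one of the diagonals $a=\pm q$. The colored differentials shift the $a$-degree by $(r-1)S(\K)$. To be independent of the precise definition of $S(\K)$, we call an integer $S$ \emph{admissible} if $(S,S)$ or $(S,-S)$ lies in $\supp^1(\K)$. For $\K_n$ with $n$ large, the value $S=0$ is admissible by Proposition~\ref{prop-monomials}.

\begin{thm}\label{thm-nogo}
Let $r\geq 2$. For all sufficiently large $n$, the following holds for every integer $S$ that is admissible for $\K_n$ and every $\tau\in\Z$. Put $\sigma=(r-1)S$.
\begin{enumerate}
\item There is no additional grading $Q$ on $\KR{\K_n^r}$ that satisfies \textup{(S)} and is such that the homology is non-zero in $(a,Q)$-degree $(i+\sigma,j+\tau)$ for all $(i,j)\in\supp^1(\K_n)$.
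\item The map $(i,j)\mapsto(i+\sigma,rj+\tau)$ does not send $\supp^1(\K_n)$ into $\supp^r(\K_n)$.
\end{enumerate}
\end{thm}

\begin{proof}
Apply Theorem~\ref{thm-support} in color $1$. For large $n$, condition (b) gives $|j|\leq i-2n+C<i$, and condition (c) does not occur. So all points of $\supp^1(\K_n)$ on the diagonals satisfy (a), and the admissible integers are bounded independently of $n$.

Let $(i_n,\pm j_n)$ be as in Proposition~\ref{prop-monomials}, so that $i_n+\sigma=6n+O(1)$. By Theorem~\ref{thm-2}(3), any two $q$-degrees that occur in $\KR{\K_n^r}$ in $a$-degree $i_n+\sigma$ differ by at most
\begin{equation}\label{eqn-width}
8n+O(1).
\end{equation}

Suppose that $Q$ is a grading as in (1). In $a$-degree $i_n+\sigma$ there are classes with $Q=\tau+j_n$ and $Q=\tau-j_n$, and one of them has $|Q|\geq j_n$. By (S), the same $a$-degree contains another class whose $q$-degree differs from that of this class by at least
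\[
(r+1)j_n\geq 12n-O(1).
\]
This contradicts \eqref{eqn-width} for large $n$.

In (2), the images of the points $(i_n,\pm j_n)$ have $a$-degree $i_n+\sigma$, and their $q$-degrees differ by $2rj_n\geq 16n-O(1)$. By \eqref{eqn-width}, they cannot both lie in $\supp^r(\K_n)$.
\end{proof}

Theorems~\ref{thm-3} and~\ref{thm-4} are the case $S=\tau=0$. If the exponential growth spectral sequence respects $a$ and $Q$, then (C) follows by considering the classes $x\otimes x_0^{\otimes(r-1)}$ in its limit, where $x_0\neq0$ has bidegree $(0,0)$.

\section{Appendix on web evaluation}\label{sec-app}

We give an algorithm that reduces a closed anchored diagram to marked circles, using only shifts that are uniform in $N$. Each step is an instance of the following lemma.

\begin{lem}\label{lem-local}
Let $D$ be a closed anchored diagram, and let $T$ be the part of $D$ in some disk, with its markings erased. Suppose that $T\in\langle s_1T_1,\dots,s_pT_p\rangle$, where the $T_i$ have no oriented cycles. Let $D_i$ be obtained from $D$ by replacing the contents of the disk by $T_i$ and marking every strand just outside the disk. Then the $D_i$ are anchored. If each $D_i$ is supported on a finite set, then so is $D$.
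\end{lem}

\begin{proof}
An oriented cycle in $D_i$ either crosses the boundary of the disk, where it meets a new marking, or it is a cycle of $D$ outside the disk. So $D_i$ is anchored. For the second claim, add the new markings to $D$ by Lemma~\ref{lem-markings}(3), and remove the markings inside the disk by Lemma~\ref{lem-markings}(2). Then substitute the $T_i$ for $T$.
\end{proof}

\begin{prop}\label{prop-finite}
Every closed anchored diagram is supported on a finite set.
\end{prop}

\begin{proof}
We use induction on the largest label $k$, and then on the number of edges with this label.

Suppose that $k\geq 2$, and let $e$ be an edge of label $k$. If $e$ is a circle without vertices, we insert a digon with labels $k-1$ and $1$, using (F5) and Lemma~\ref{lem-local}. This does not change the number of edges of label $k$. Since $k$ is maximal, we may now assume that $e$ runs from a merge vertex to a split vertex. After sliding the merge vertex along $e$, we may also assume that $e$ has no crossings.

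A neighborhood of $e$ is then a web $T\colon(k_1,k_2)\to(k)\to(k_3,k_4)$. If $k_2>1$, insert a digon with labels $(k_2-1,1)$ into the second incoming edge. If $k_3>1$, insert a digon with labels $(1,k_3-1)$ into the first outgoing edge. Then reassociate. By (F5), $T$ is a direct summand of a shift of an upward web whose only edge of label $k$ occurs in the piece
\[
(k-1,1)\to(k)\to(1,k-1).
\]
This piece is the term $W_1$ in the complex of a crossing with labels $k-1$ and $1$. By (F2), it lies in $\langle c_+,qW_0\rangle$. Both $c_+$ and $W_0$ are oriented upwards and only have labels less than $k$. So Lemma~\ref{lem-local} reduces the number of edges of label $k$.

If $k=1$, we have a link diagram with a marking on every component. We use induction on the number of crossings, and then on the number of crossing changes needed to obtain a diagram of an unlink. By (F2) we have $c_\pm\in\langle c_\mp,W_0q,W_0q^{-1}\rangle$, where $W_0$ is the oriented smoothing. So Lemma~\ref{lem-local} reduces the claim to diagrams of unlinks.

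By (F3) and Lemma~\ref{lem-markings}(1), the complex of such a diagram is a monomial shift of a tensor product of marked circles. A circle with one marking is the cone of multiplication by $x$ on $a^{-1}q\,\C[x]/(x^N)$. Its homology is two-dimensional, in degrees $a^{-1}q$ and $aq$. Further markings are covered by Lemma~\ref{lem-markings}(2).
\end{proof}

\end{document}
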